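\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\M}{{\mathfrak M}}
\newcommand{\hh}{{\mathfrak h}}
\newcommand{\bb}{{\mathfrak b}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\eps}{\varepsilon}

\title[Mixed-norm Strichartz estimates on the torus]{The sharp range of the scale-invariant $L^2_tL^p_x$ Strichartz estimate on tori of large even dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the scale-invariant $L^2_tL^p_x$ Strichartz estimate for the Schr\"odinger equation on $\T^d$. On $\R^d$ it holds for $p\ge\frac{2d}{d-2}$. We show that, for all sufficiently large even $d$, it holds on $\T^d$ if and only if $p>\frac{2(d-1)}{d-3}$. This condition is sufficient in all large dimensions and necessary in all even dimensions $d\ge4$. Thus, unlike the estimates with equal exponents, it fails on a whole interval of supercritical $p$. We also show that in even dimensions the Keel--Tao endpoint loses more than any power of $\log N$. The positive result lies outside the range of mixed-norm decoupling. Its proof combines the circle method with additive combinatorics and point--line incidence bounds.
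\end{abstract}

\maketitle

\section{Introduction}

\subsection{Introduction and main result}
We consider the free Schr\"odinger evolution on $\T^d=(\R/\Z)^d$, normalized to have period one in time:
\[
U(t)f(x)=\sum_{k\in\Z^d}\hat f(k)\,e(k\cdot x+t|k|^2),\qquad e(z)=e^{2\pi iz}.
\]
For an integer $N\ge1$ and $2\le p\le\infty$, let $S_p(N)$ be the best constant in
\begin{equation}\label{e:Str}
\|U(t)f\|_{L^2_tL^p_x(\T\times\T^d)}\le S_p(N)\,N^{\frac d2-1-\frac dp}\|f\|_{L^2},
\qquad\operatorname{supp}\hat f\subset[-N,N]^d.
\end{equation}
The power of $N$ is the one dictated by scaling. We say that the \emph{scale-invariant estimate} holds if $\sup_NS_p(N)<\infty$. On $\R\times\R^d$ with $d\ge3$, the endpoint theorem of Keel--Tao \cite{KT} and Bernstein's inequality give this estimate for every $p\ge\frac{2d}{d-2}$.

On the torus, the theory with equal exponents in time and space was begun by Bourgain \cite{B93}. The following statement is due to Bourgain--Demeter \cite{BD}; for the removal of $N^\eps$ see also \cite{B93} and Killip--Vi\c{s}an \cite{KV}.

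\begin{theorem}[\cite{BD}]\label{t:BD}
Let $\operatorname{supp}\hat f\subset[-N,N]^d$. Then
\[
\|U(t)f\|_{L^p(\T^{1+d})}\lesssim_\eps N^{\frac d2-\frac{d+2}p+\eps}\|f\|_{L^2},\qquad p\ge\tfrac{2(d+2)}d,
\]
for all $\eps>0$. If $p>\frac{2(d+2)}d$, one may take $\eps=0$.
\end{theorem}

At the critical exponent the loss is now known to be exactly a power of $\log N$; see Wei \cite{Wei} and the references there.

Much less is known when the time exponent is smaller than the space exponent. In their work on the periodic Zakharov system, Kinoshita--Nakamura--Sanwal \cite[Section 6.2]{KNS} asked whether
\begin{equation}\label{e:KNS}
S_{\frac{2d}{d-2}}(N)\lesssim_\eps N^\eps,
\end{equation}
and noted the absence of sharp results in this regime. Burq--G\'erard--Tzvetkov \cite{BGT} give the bound $N^{1/2}$. Dasu--Jung--Li--Madrid \cite{DJLM} obtained $N^{2/d+\eps}$, and proved that the decoupling constant does not improve when the time exponent is lowered.

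By analogy with Theorem \ref{t:BD}, one would expect the scale-invariant estimate for all $p>\frac{2d}{d-2}$, with a logarithmic loss at the endpoint. Both expectations are false. Our main result identifies the correct threshold.

\begin{theorem}\label{t:main}
There is an absolute constant $d_0$ with the following property. If $d\ge d_0$ and
\begin{equation}\label{e:range}
\frac{2(d-1)}{d-3}<p\le\infty,
\end{equation}
then $\sup_NS_p(N)<\infty$. If $d\ge d_0$ is even, then $\sup_NS_p(N)=\infty$ for all other $p\ge2$.
\end{theorem}

For $p<\frac{2d}{d-2}$, constant functions show that $S_p(N)$ is unbounded. The remaining exponents are covered by the next theorem, which does not need $d$ to be large.

\begin{theorem}\label{t:neg}
Let $d\ge4$ be even, let $\frac{2d}{d-2}\le p\le\frac{2(d-1)}{d-3}$, and put $\kappa=2-(d-1)(1-\frac2p)\in[0,\frac2d]$. There is $c>0$ such that, for all large $N$,
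\[
S_p(N)\ge
\begin{cases}
\exp\big(c(\log N)^\kappa/\log\log N\big)&(\kappa>0),\\
(\log\log N)^c&(\kappa=0).
\end{cases}
\]
In particular, $N^\eps$ in \eqref{e:KNS} cannot be replaced by any power of $\log N$.
\end{theorem}

Part of the positive argument works for all $d\ge5$.

\begin{theorem}\label{t:all}
Let $d\ge5$.
\begin{enumerate}
\item The scale-invariant estimate holds for $p>\frac{2(d-2)}{d-4}$.
\item If $S_{p_0}(N)\lesssim_\eps N^\eps$ for some $p_0\ge2$, then the scale-invariant estimate holds for $p>\max\{p_0,\frac{2(d-1)}{d-3}\}$.
\end{enumerate}
\end{theorem}

Hence \eqref{e:KNS} would make \eqref{e:range} the exact range in every even dimension $d\ge6$. Our method also reduces the loss at the endpoint.

\begin{corollary}\label{c:end}
If $d\ge d_0$, then $S_{\frac{2d}{d-2}}(N)\lesssim_\eps N^{\frac2{3d}+\eps}$.
\end{corollary}

\begin{remark}
We do not prove \eqref{e:KNS}, and we do not know whether \eqref{e:range} is necessary in odd dimensions. The constant $d_0$ is effective but very large.
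\end{remark}

\subsection{A concentration estimate}
Divide $\T^d$ into $N^d$ grid cubes of side $1/N$. For $1\le n\le N^d$, a measurable set $E\subset\T\times\T^d$ is an \emph{$n$-set} if each time slice $E_t$ is a union of at most $n$ grid cubes. We write
\[
\mu=nN^{-d},\qquad D(n)=N^2\sup\int_E|U(t)f(x)|^2\,dx\,dt,
\]
where the supremum is over all $n$-sets and all $f$ as in \eqref{e:Str} with $\|f\|_2=1$. The positive half of Theorem \ref{t:main} follows from a bound that is uniform in $N$.

\begin{theorem}\label{t:conc}
If $d\ge d_0$, then $D(n)\lesssim_\eps n^{\frac2{d-1}+\eps}$.
\end{theorem}

The Tomas--Stein argument gives the exponent $\frac2{d-2}$. To reach $\frac2{d-1}$, one must save a factor $H^{1/2}$ over the dispersive estimate for time differences with denominator about $H$. We do this in two ways.

When $H$ is smaller than $N$ by a power, the Schr\"odinger kernel has sparse support. This gives the saving unless the slices cluster on translates of rational points with small denominators. On such clusters we use the almost orthogonality of quadratic phases instead.

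In the remaining range we transfer the problem to $(\Z/q\Z)^{1+d}$. Two slices interact only if they nearly saturate the uncertainty principle, so they contain approximate subgroups, and the time difference determines a dilation between these. The interacting pairs of times then become point--line incidences. The additive combinatorics costs $q^{C}$ with $C$ independent of $d$, while the gains are of the form $q^{cd}$. This is why $d$ must be large.

We close with a comparison to earlier work. For eigenfunctions of the Laplacian, \eqref{e:Str} is Bourgain's discrete restriction problem for the sphere. There Bourgain--Demeter \cite{BD} reached the same exponent $\frac{2(d-1)}{d-3}$ with an $N^\eps$ loss, and Pezzi \cite{Pezzi} removed the loss for $p>\frac{2d}{d-4}$. In that problem the exponent comes from Kloosterman sums, which are unavailable when $E_t$ varies with $t$, and it is not expected to be sharp. Our Lemma \ref{l:low} adapts the major arc argument of \cite{B93}. The representation of a solution as the projection of a bounded function, followed by averaging of projections modulo primes, is taken from Wei \cite{Wei}, who credits Lewko for the use of primes. Additive energy and incidences were first applied to finite paraboloids by Mockenhaupt--Tao \cite{MT}; see also Lewko \cite{Lewko}.

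The paper is organized as follows. Section \ref{s:pre} collects the kernel estimates. Sections \ref{s:small} and \ref{s:large} treat small and large $n$, and Section \ref{s:proof} deduces the positive results. Theorem \ref{t:neg} is proved in Section \ref{s:neg}. The Appendix contains two remarks.

\section{Preliminaries}\label{s:pre}

In Sections \ref{s:pre}--\ref{s:proof} we assume that $d\ge5$ and that $N$ is large. Implicit constants may depend on $d,p,\eps$, and the small number $\eps>0$ may change from line to line. ``For large $d$'' means for $d$ above an absolute constant. We write $\|y\|$ for the $\ell^\infty$ distance from $y$ to the integer lattice, $g_t=g(t,\cdot)$, and $G_q=(q^{-1}\Z/\Z)^d$. A bar over a residue denotes its inverse. The divisor bound is used freely.

\begin{lemma}\label{l:red}
We have $S_p(N)^2\lesssim\sum_nn^{-(1-\frac2p)}D(n)$, where $n\le N^d$ runs over powers of two.
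\end{lemma}

\begin{proof}
Let $u=U(t)f$ with $\|f\|_2=1$, and let $m_1(t)\ge m_2(t)\ge\cdots$ be the suprema of $|u_t|^2$ over the grid cubes. By the frequency localization, each cube $c$ satisfies
\[
\sup_c|u_t|^2\lesssim N^d\int_{\T^d}\frac{N^d}{(1+N\|y\|)^{2d}}\int_c|u_t(x+y)|^2\,dx\,dy.
\]
Translates of $u$ are solutions. Summing over the top $n$ cubes therefore gives $n\int m_n\,dt\lesssim N^{d-2}D(n)$. It remains to use $\|u_t\|_p^2\lesssim\sum_n(nN^{-d})^{2/p}m_n(t)$.
\end{proof}

Theorem \ref{t:BD} and H\"older's inequality give
\begin{equation}\label{e:BD}
D(n)\lesssim N^{2+\eps}\mu^{\frac2{d+2}}.
\end{equation}
Define
\[
K_t(x)=\sum_{k\in\Z^d}e^{-\pi|k|^2/N^2}e(k\cdot x+t|k|^2)
\]
and
\[
\mathcal B(g)=N^2\iint\langle K_{t-s}*g_s,g_t\rangle\,ds\,dt=N^2\sum_ke^{-\pi|k|^2/N^2}|\hat g(|k|^2,k)|^2.
\]
Then $\mathcal B^{1/2}$ is a seminorm. By duality, $D(n)\lesssim\sup\mathcal B(g)$ over all $g$ with $\|g\|_2\le1$ that are supported in an $n$-set.

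Let $t=a/q+\beta$ with $(a,q)=1$. By Poisson summation, $K_t(x)$ is the product over $i=1,\dots,d$ of
\begin{equation}\label{e:Poisson}
\sum_{m\in\Z}\gamma_a(m)\Phi_\beta(x_i-m/q),
\end{equation}
where
\[
\gamma_a(m)=\frac1q\sum_{l\bmod q}e\Big(\frac{al^2+ml}q\Big),\qquad
\Phi_\beta(z)=\zeta^{-\frac12}e^{-\pi z^2/\zeta},\qquad\zeta=N^{-2}-2i\beta.
\]
We have $|\gamma_a|\le(2/q)^{1/2}$. If $W\sim1+N^2|\beta|$, then $|\zeta|\sim WN^{-2}$ and $\operatorname{Re}\zeta^{-1}\sim N^2W^{-2}$. Hence, when $H\sim qW\lesssim N$,
\begin{equation}\label{e:kernel}
|K_t(x)|\lesssim N^dH^{-\frac d2}\exp\big(-c(N\|qx\|/H)^2\big).
\end{equation}

The \emph{height} of a time is $\hh(t)=\min_{q\ge1}\max\{q,N^2\|qt\|\}$. Dirichlet's theorem gives $\hh\le N$, and $|\{\hh\le H\}|\le2H^2N^{-2}$. For $\|g\|_2\le1$ supported in an $n$-set, put
\[
\mathcal T_H(g)=N^2\iint_{\hh(t-s)>H}|\langle K_{t-s}*g_s,g_t\rangle|\,ds\,dt.
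\]
Since $\|g_t\|_1\le\mu^{1/2}\|g_t\|_2$, summing \eqref{e:kernel} over dyadic heights gives
\begin{equation}\label{e:tail}
\mathcal T_H(g)\lesssim nH^{2-\frac d2}.
\end{equation}
The point of the next lemma is that it has no factor $N^\eps$.

\begin{lemma}\label{l:low}
For such $g$ and $1\le H\le N/10$, we have $\mathcal B(g)\lesssim H(nH)^\eps+\mathcal T_H(g)$.
\end{lemma}

\begin{proof}
Take a smooth $\chi_0$ with $\one_{[-1,1]}\le\chi_0\le\one_{[-2,2]}$. On $\T$ set
\[
\chi(t)=\sum_{q\le H}\ \sum_{a\in\Z,\,(a,q)=1}\chi_0\big(N^2q(t-a/q)/H\big).
\]
The summands have disjoint supports, so $0\le\chi\le1$, and $\chi=1$ on $\{\hh\le H\}$. Let
\[
\omega(\tau)=\sum_ke^{-\pi|k|^2/N^2}|\hat g(|k|^2+\tau,k)|^2 .
\]
This is a measure on $\Z$ of mass at most one, and
\[
\mathcal B(g)\le N^2\sum_\tau|\hat\chi(\tau)|\,\omega(\tau)+\mathcal T_H(g).
\]
The term $\tau=0$ equals $\hat\chi(0)\mathcal B(g)\le\mathcal B(g)/2$ and can be absorbed. Let $\operatorname{d}_H(\tau)$ be the number of divisors of $\tau$ in $[1,H]$. The Ramanujan sum modulo $q$ at $\tau$ is bounded by $(q,\tau)$, so
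\[
N^2|\hat\chi(\tau)|\lesssim\frac H{1+|\tau|N^{-2}}\sum_{q\le H}\frac{(q,\tau)}q
\lesssim H\log(2H)\frac{\operatorname{d}_H(\tau)}{1+|\tau|N^{-2}}.
\]
Fix a large integer $A$. If $H^A>N$, the divisor bound finishes the proof. Otherwise, for $b\le H^A$, \eqref{e:kernel} gives
\[
\omega(b\Z)=\frac1b\sum_{a\bmod b}\int\langle K_{a/b}*g_s,g_{s+a/b}\rangle\,ds
\lesssim\frac nb\sum_{q\mid b}q^{1-\frac d2}\lesssim\frac nb.
\]
Therefore
\[
\sum_\tau\operatorname{d}_H(\tau)^A\omega(\tau)
\lesssim\sum_{b_1,\dots,b_A\le H}\frac n{\operatorname{lcm}(b_1,\dots,b_A)}\lesssim_AnH.
\]
H\"older's inequality yields $\sum_\tau\operatorname{d}_H(\tau)\omega(\tau)\lesssim_A(nH)^{1/A}$.
\end{proof}

From now on we write
\[
H_0=n^{\frac2{d-1}}.
\]

\section{Sparse kernels: the case of small $n$}\label{s:small}

\begin{proposition}\label{p:small}
Assume either {\rm(i)} $H_0\le N^{1/20}$, or {\rm(ii)} $d$ is large and $H_0\le N^{0.998}$. Then $D(n)\lesssim H_0^{1+\eps}$.
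\end{proposition}

Let $H_1=H_0^{(d-3)/(d-4)}$. Then $H_1\le N^{1/10}$ in case (i) and $H_1\le N^{0.999}$ in case (ii). By \eqref{e:tail}, $\mathcal T_{H_1}(g)\lesssim H_0$. In view of Lemma \ref{l:low}, only the heights between $H_0$ and $H_1$ remain. They are covered by the sets
\[
\M_q=\{a/q+\beta:\ (a,q)=1,\ W\le1+N^2|\beta|<2W\},\qquad L\le q<2L,
\]
where $L,W\ge1$ are dyadic and $H:=LW$ satisfies $H_0\lesssim H\lesssim H_1$. There are $O(H_0^\eps)$ such pairs $(L,W)$, and we fix one. Note that $N^2|\M_q|\lesssim H$. We have to estimate
\[
I(g,g')=N^2\sum_{L\le q<2L}\iint_{t-s\in\M_q}|\langle K_{t-s}*g_s,g'_t\rangle|\,ds\,dt.
\]

A \emph{$q$-cell} is the preimage under $x\mapsto qx$ of a cube in the grid of side $1/\lceil N/H\rceil$ in $\T^d$. If two $q$-cells $C,C'$ come from cubes that are $j$ steps apart, then \eqref{e:kernel} gives
\begin{equation}\label{e:cell}
|K_t(x-y)|\lesssim N^dH^{-\frac d2}e^{-cj^2}\qquad(t\in\M_q,\ x\in C,\ y\in C').
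\end{equation}

\subsection{Removing the rational clusters}
For $y\in\T^d$ let $\bb(y)=\min_{b\ge1}\max\{b,N\|by\|\}$, and put
\[
\Omega_B=\{\bb\le B\}=\bigcup_{b\le B}\{y:\|by\|\le B/N\}.
\]
Let $E$ be an $n$-set. For each $t$, repeat the following step as long as possible. If some translate of $\Omega_B$, with $B\le H_0^{1/2}$ dyadic, meets what is left of $E_t$ in measure greater than $\mu BH_0^{-1/2}$, remove this intersection. There are finitely many possible slices, so the choices can be made measurably.

We obtain a partition $E=E^0\cup\bigcup_BE^B$. Each slice of $E^B$ is covered by at most $H_0^{1/2}/B$ translates of $\Omega_B$, and
\begin{equation}\label{e:good}
\int_{E^0_t}\frac{dy}{\min\{\bb(x-y),H_0^{1/2}\}}\lesssim\mu H_0^{-\frac12+\eps}\qquad\text{for all }t,x.
\end{equation}
Since $\mathcal B^{1/2}$ is a seminorm, we may treat these parts separately. We begin with $E^0$.

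\begin{lemma}\label{l:R}
Let $\mathcal R(y)=\#\{q\in[L,2L):\|qy\|\le H/N\}$. There is a set $Z\subset\T^d$ with $N^d|Z|\lesssim nH_0^{-1/2}$ outside which
\[
\mathcal R(y)\lesssim H/\min\{\bb(y),H_0^{1/2}\}.
\]
\end{lemma}

\begin{proof}
Put $\sigma=H/N$, and consider the lattice of vectors $(b/2L,(by-z)/\sigma)$ with $b\in\Z$ and $z\in\Z^d$. Let $\lambda_1\le\dots\le\lambda_j\le1$ be those of its successive minima, in the $\ell^\infty$ norm, that are at most one. They are attained by independent vectors with first parameters $b_1,\dots,b_j$. These are nonzero because $\sigma<1$, so $\lambda_i\ge1/2L$. Counting lattice points in the unit cube gives $\mathcal R(y)\lesssim(\lambda_1\cdots\lambda_j)^{-1}$; see \cite[Section 3.5]{TV}.

If $j=0$, then $\mathcal R(y)=0$. If $j=1$, then $\bb(y)\le2\lambda_1H$, and the asserted bound follows. So we may take for $Z$ the set where $j\ge2$ and $\lambda_1\cdots\lambda_j\le H_0^{1/2}/H$.

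Suppose that $\sum h_ib_i=0$ with integers $|h_i|\le c/(\lambda_i\sigma)$, where $c=1/10d$. Then $\sum h_i(b_iy-z_i)$ is an integer vector of norm less than one, so it vanishes. By independence, all $h_i=0$. In particular the sums $\sum h_ib_i$ with $0\le h_i\le c/\sigma$ are distinct. They have size $O(N)$, so $\sigma^{-j}\lesssim N$. Thus $Z$ is empty in case (i), and $j\le1000$ in case (ii).

In case (ii), fix $j$, the $b_i$, and the dyadic sizes of the $\lambda_i$. There are $O(N^{1000})$ choices. Each coordinate $x$ of $y$ satisfies $\|b_ix\|\lesssim\lambda_i\sigma$ for all $i$. Majorize the $i$-th condition by $O(\lambda_i\sigma)$ times a Fej\'er kernel in $b_ix$, whose degree is a small multiple of $1/(\lambda_i\sigma)$. By the previous paragraph, the product of these kernels has integral one. Hence each coordinate lies in a set of measure $O(\prod_i\lambda_i\sigma)=O(\sigma^2H_0^{1/2}/H)$. For large $d$ we conclude that
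\[
N^d|Z|\lesssim N^{1000}\sigma^dH_0^{\frac d2}\lesssim H_0^{\frac d2-1}=nH_0^{-\frac12}.\qedhere
\]
\end{proof}

Let $\|g\|_2\le1$, with $g$ supported in $E^0$. We use \eqref{e:cell}, the inequality $\|g_t\one_C\|_1^2\le|E^0_t\cap C|\,\|g_t\one_C\|_2^2$, and Cauchy--Schwarz. Together with Lemma \ref{l:R} and \eqref{e:good}, they give
\begin{equation}\label{e:Igood}
I(g,g)\lesssim H^{1-\frac d2}\sup_{t,x}N^d\int_{E_t^0}\mathcal R(x-y)\,dy
\lesssim H^{2-\frac d2}nH_0^{-\frac12+\eps}\lesssim H_0^{1+\eps}.
\end{equation}

\subsection{Almost orthogonality of quadratic phases}

\begin{lemma}\label{l:chirp}
Let $b\mid q$, $h=(b,q/b)$ and $1\le w\le W$. If $\phi$ is supported in a translate of $G_b+[-w/N,w/N]^d$, then
\[
N^2\int_{\M_q}\|K_t*\phi\|_\infty^2\,dt\lesssim N^dH^{1-d}(bw)^{d-1}\frac{hW}w\|\phi\|_2^2.
\]
\end{lemma}

\begin{proof}
After splitting $\phi$ into $2^d$ parts and translating, we may assume that it is supported in $2G_b+[-w/N,w/N]^d$. Let $\psi$ be the periodization of
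\[
\sum_{j\in\{0,\dots,b-1\}^d}e^{-\pi N^2|x-2j/b|^2/w^2},
\]
so that $\psi\gtrsim1$ on this set. Linearize the supremum by a function $y(t)$. By duality and Schur's test, it suffices to bound $\sup_tN^2\int_{\M_q}|\Gamma(t,t')|\,dt'$, where
\[
\Gamma(t,t')=\int_{\T^d}K_t(y(t)-x)\overline{K_{t'}(y(t')-x)}\,\psi(x)\,dx.
\]
Write $t=a/q+\beta$ and $t'=a'/q+\beta'$. By \eqref{e:Poisson}, $\Gamma$ is a product of $d$ factors of the form
\begin{multline*}
\sum_{m,m'\in\Z}\Big(\sum_{j\bmod b}\gamma_a(m-2jq/b)\overline{\gamma_{a'}(m'-2jq/b)}\Big)\\
\times\int_\R\Phi_\beta(y-m/q-z)\overline{\Phi_{\beta'}(y'-m'/q-z)}\,e^{-\pi N^2z^2/w^2}dz.
\end{multline*}

We first estimate the sum over $j$. A shift of the variable of summation shows that $\gamma_a(m+2al)=\gamma_a(m)e(-(al^2+ml)/q)$. Taking $l=-\bar ajq/b$, we get
\[
\gamma_a(m-2jq/b)=\gamma_a(m)\,e\Big(\frac{-\bar a(q/b)j^2+\bar amj}b\Big).
\]
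So the sum over $j$ is $O(1/q)$ times a Gauss sum modulo $b$ with leading coefficient $(\bar a'-\bar a)q/b$. It is therefore $O(bq^{-1}\varrho^{-1/2})$, where $\varrho$ is the denominator of the fraction $(a-a')/(b/h)$.

The integrand in $z$ is a complex Gaussian whose exponent has leading term $-\pi\Sigma z^2$, where
\[
\Sigma=\frac1\zeta+\frac1{\overline{\zeta'}}+\frac{N^2}{w^2}.
\]
The integral is at most $|\Sigma|^{-1/2}$ times the maximum modulus of the integrand. To see this, move the maximum to $z=0$ and take the Fourier transform of the Gaussian. These maxima have sum $O(1)$ over $m,m'$, because $w\le W\lesssim N/q$. All three terms of $\Sigma$ have positive real part, and the sum of the first two has modulus at least $2|\beta-\beta'|/|\zeta\zeta'|$. Hence
\[
|\Sigma|\gtrsim\frac{N^2}{w^2}+\frac{N^4|\beta-\beta'|}{W^2}.
\]
Including the factor $|\zeta\zeta'|^{-1/2}\sim N^2/W$, we obtain
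\[
|\Gamma(t,t')|\lesssim\Big(\frac{Nbw}H\Big)^d\varrho^{-\frac d2}\Big(1+\frac{w^2}{W^2}N^2|\beta-\beta'|\Big)^{-\frac d2}.
\]
Since $d\ge5$, the sum of $\varrho^{-d/2}$ over $a'$ is $O(qh/b)$. The last factor has integral $O(W^2/w^2)$ against $N^2d\beta'$. Multiplying these bounds and using $qW\sim H$ proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{p:small}: the clusters}

\begin{lemma}\label{l:star}
Let $B\le H_0^{1/2}$. Suppose that $g$ and $g'$ are supported in $n$-sets, and that each $g_t$ and each $g'_t$ is supported in a translate of $\Omega_B$. Then
\[
I(g,g')\lesssim BH_0^{\frac12+\eps}\|g\|_2\|g'\|_2.
\]
\end{lemma}

\begin{proof}
Write $g=\sum_{b\le B}g^b$ with disjoint supports, where each slice of $g^b$ is supported in a translate of $\{\|by\|\le B/N\}$. Decompose $g'$ in the same way. Given $b$ and $q$, put
\[
b_1=(b,q),\qquad r=b/b_1,\qquad h=(b_1,q/b_1),\qquad w=\min\{B/b,W\},
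\]
and
\[
\nu_{b,q}=(b_1w)^{d-1}\frac{hW}w+\Big(\frac{BH}N\Big)^d.
\]

Consider the intersection of a translate of $\{\|by\|\le B/N\}$ with a $q$-cell $C$. In each coordinate it is covered by
\[
O\big(1+\operatorname{lcm}(b,q)\max\{B/b,W\}/N\big)
\]
translates of $b_1^{-1}\Z+[-w/N,w/N]$. Indeed, the differences $m/b-m'/q$ are multiples of $1/\operatorname{lcm}(b,q)$, and each value determines $m/b$ modulo $b_1^{-1}\Z$.

If $\operatorname{lcm}(b,q)\max\{B/b,W\}\le N$, we apply Lemma \ref{l:chirp} with $b_1$ in place of $b$. Otherwise the intersection has measure $O((BH/N^2)^d)$, and we apply \eqref{e:kernel} and Cauchy--Schwarz. In either case,
\[
N^2\int_{\M_q}\|K_t*(g^b_s\one_C)\|_\infty^2\,dt\lesssim N^dH^{1-d}\nu_{b,q}\|g^b_s\one_C\|_2^2.
\]
We estimate the other function in $L^1_x$, using that its slices have measure at most $\mu$. This bounds the contribution to $I$ of $q$, $g^b\one_C$ and $g'^{b'}\one_{C'}$ by
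\[
H^{1-\frac d2}(n\nu_{b,q})^{\frac12}\|g^b\one_C\|_2\|g'^{b'}\one_{C'}\|_2 .
\]
By symmetry the same holds with $\nu_{b',q}$. We use the geometric mean of the two bounds.

By \eqref{e:cell}, pairs of cells more than $H^\eps$ steps apart contribute $O(\|g\|_2\|g'\|_2)$ in total. For the other pairs we apply Cauchy--Schwarz in $b$ and $b'$, using $\sum_{b\le B}(b,q)/b\lesssim H^\eps$, and then in the cells and in $q$. This gives
\begin{equation}\label{e:star}
I(g,g')\lesssim\Big(1+H^{1-\frac d2+\eps}n^{\frac12}\max_{b\le B}\sum_qr\,\nu_{b,q}^{1/2}\Big)\|g\|_2\|g'\|_2.
\end{equation}

Fix $b$. There are $O(H^\eps)$ choices of $h\mid b_1\mid b$. For each of them $q$ is a multiple of $b_1h$, so the number of $q$ is $O\big(\frac H{b_1w}\cdot\frac w{hW}\big)$. Since $b_1w\le B/r$ and $d\ge5$, the first term of $\nu_{b,q}$ contributes to $\sum_qr\nu_{b,q}^{1/2}$ at most a constant times
\[
Hr(b_1w)^{\frac{d-3}2}\Big(\frac w{hW}\Big)^{\frac12}\le HB^{\frac{d-3}2}.
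\]
The second term contributes $O(HB(BH/N)^{d/2})$. This is no larger, because $B^5(H/N)^d\lesssim1$ in both cases (i) and (ii). So the factor in parentheses in \eqref{e:star} is bounded by a constant times
\[
1+H^{2-\frac d2+\eps}H_0^{\frac{d-1}4}B^{\frac{d-3}2}
\lesssim1+H_0^{1+\eps}\big(BH_0^{-\frac12}\big)^{\frac{d-3}2}\lesssim BH_0^{\frac12+\eps}.\qedhere
\]
\end{proof}

A function $g$ supported in $E^B$ is a sum of at most $H_0^{1/2}/B$ functions with disjoint supports, each as in Lemma \ref{l:star}. Hence $I(g,g)\lesssim H_0^{1+\eps}\|g\|_2^2$. Together with \eqref{e:Igood}, this proves Proposition \ref{p:small}.

\section{Approximate subgroups and incidences: the case of large $n$}\label{s:large}

\begin{proposition}\label{p:large}
If $d$ is large and $H_0\ge N^{0.998}$, then $D(n)\lesssim N^\eps H_0$.
\end{proposition}

Let $\Pi$ be the orthogonal projection of $L^2(\T^{1+d})$ onto the frequencies $(\tau,k)$ with $\tau=|k|^2$. Let $\Pi_q$ be the projection onto those with $\tau\equiv|k|^2\pmod q$. Then
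\[
(\Pi_qg)_t=\frac1q\sum_{a\bmod q}U(a/q)g_{t-a/q},
\]
and $U(a/q)$ is convolution with a measure on $G_q$. So $\Pi_q$ acts as an orthogonal projection on each coset of $(q^{-1}\Z/\Z)^{1+d}$. We identify such a coset with $\Z/q\Z\times(\Z/q\Z)^d$, and write $U_a$ for the action of $U(a/q)$ on $(\Z/q\Z)^d$.

Let $q$ be odd and squarefree, and let $b=(a,q)$. By the evaluation of Gauss sums,
\begin{equation}\label{e:Ua}
|U_a(x,y)|=(q/b)^{-\frac d2}\one_{x\equiv y\ (\mathrm{mod}\ b)}.
\end{equation}
If $b=1$, then $U_a(x,y)$ is a constant multiple of $e(-\overline{4a}\,|x-y|^2/q)$.

Throughout this section $J=10^{10}$.

\subsection{An estimate on a finite group}
We use the following standard facts about finite subsets of an abelian group \cite[Chapters 2 and 6]{TV}.
\begin{itemize}
\item Ruzsa's inequality: $\#A\cdot\#(B-C)\le\#(A-B)\cdot\#(A-C)$.
\item The Pl\"unnecke--Ruzsa inequality: if $\#(A-B)\le K\#B$, then $\#(A+A-A)\le K^3\#B$.
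\item The Balog--Szemer\'edi--Gowers theorem: if $K\ge2$ and $a_1+a_2=a_3+a_4$ has at least $(\#A)^3/K$ solutions in $A$, then some $A'\subset A$ has $\#A'\ge K^{-C}\#A$ and $\#(A'-A')\le K^C\#A$. Here $C$ is absolute.
\end{itemize}
We also use a theorem of Stevens--de Zeeuw \cite{SdZ}: if $\ell$ is prime and $k\le\ell$, then $k$ points and $k$ lines in $\F_\ell^2$ have $O(k^{22/15})$ incidences.

\begin{proposition}\label{p:finite}
Let $d$ be large. Let $q=\ell m$ be odd and squarefree, where $\ell$ is prime, $m>1$, and every prime factor of $m$ is $\sim q^{1/J}$. Put $G=(\Z/q\Z)^d$ and $V=q^{d/2}$. Let $X\subset\Z/q\Z\times G$. Assume that every slice $X_t$ has at most $\nu$ points, and has
\begin{enumerate}
\item[(a)] at most $q^2$ points in each residue class modulo $\ell$;
\item[(b)] at most $q^2Vm^{-d}$ points in each residue class modulo $m$.
\end{enumerate}
Then
\[
q\,\|\one_X\Pi_q\one_X\|\lesssim q^\eps+q^{3/J}V^{-1}\min\big\{(\nu\,\#X)^{\frac12},\ \nu m\ell^{\frac7{15}}\big\}.
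\]
\end{proposition}

\begin{proof}
We may assume that $q$ is large. In this proof $A\lessapprox B$ means $A\le q^CB$, where $C$ is an absolute constant, in particular independent of $d$. By (b), a residue class modulo $b\mid m$ contains at most $q^2Vb^{-d}$ points of $X_t$. In particular $\#X_t\le q^2V$. We must estimate
\[
q\|\Pi_qg\|_2^2=\sum_{s,t}\langle U_{t-s}g_s,g_t\rangle
\]
for $g$ supported in $X$ with $\|g\|_2\le1$.

\smallskip\noindent\emph{Step 1: differences that are not units.}
Let $b=(t-s,q)$ with $1<b<q$. Apply \eqref{e:Ua}, together with (a) if $\ell\mid b$ and with (b) if $b\mid m$. For large $d$ we get
\[
\|\one_{X_t}U_{t-s}\one_{X_s}\|\lesssim q^{2-d/2J}\le q^{-2}.
\]
Thus the pairs $(s,t)$ for which $t-s$ is not a unit, including $s=t$, contribute $O(1)$.

\smallskip\noindent\emph{Step 2: additive structure.}
Let $\mathcal F$ have kernel $V^{-1}e(x\cdot y/q)$, and put $\widehat B(x)=\sum_{y\in B}e(x\cdot y/q)$. For a unit $a$,
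\begin{equation}\label{e:AB}
\|\one_AU_a\one_B\|=\|\one_A\mathcal F\one_{\overline{2a}B}\|\le V^{-1}(\#A\,\#B)^{\frac12}.
\end{equation}
Suppose that $\#A,\#B\le q^2V$ and $\|\one_A\mathcal F\one_B\|\gtrapprox1$. Passing to a Hilbert--Schmidt norm gives $\|\one_A\mathcal F\one_B\|^4\le V^{-4}\sum_{x,x'\in A}|\widehat B(x-x')|^2$. So for some $x'$,
\begin{equation}\label{e:spec}
\sum_{x\in A}|\widehat B(x-x')|^2\gtrapprox V^3.
\end{equation}
It follows that $\#B\gtrapprox V$. By Cauchy--Schwarz, the number $V^{-2}\sum_x|\widehat B(x)|^4$ of additive quadruples in $B$ is $\gtrapprox V^3$. Hence $B$ has a subset $B_1$ with $\#B_1\gtrapprox V$ and $\#(B_1-B_1)\lessapprox V$.

Call $A$ a \emph{piece} if $q^{-C_1}V\le\#A\le q^2V$ and $\#(A-A)\le q^{C_1}V$. Choose a maximal disjoint family of pieces in each $X_s$, and let $X^0_s$ be what is left. If $C_1$ is a large absolute constant, the last paragraph shows that $\|\one_{X_t}U_{t-s}\one_{X^0_s}\|\le1/q$ whenever $t-s$ is a unit. So $q\|\Pi_q(g\one_{X^0})\|_2^2\lesssim1$, and we may assume that $g$ is supported on the pieces. There are at most $q^{C_2}$ of them in total, where $C_2=C_1+3$.

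For pieces, write $B\approx B'$ if $\#(B-B')\lessapprox V$. By Ruzsa's inequality this relation is transitive along chains of absolutely bounded length. We claim that, for pieces $A,B,B'$,
\begin{equation}\label{e:trans}
\|\one_A\mathcal F\one_B\|\gtrapprox1\quad\text{and}\quad\|\one_A\mathcal F\one_{B'}\|\gtrapprox1
\qquad\Longrightarrow\qquad B\approx B'.
\end{equation}
Multiply the inequalities \eqref{e:spec} for $B$ and $B'$, and pigeonhole the difference of the two variables of summation, which lies in $A-A$. For some $z$ we obtain
\[
V^5\lessapprox\sum_{x\in G}|\widehat B(x)|^2|\widehat{B'}(x+z)|^2\le V^2\sum_{y\in G}\#\big(B\cap(B'+y)\big)^2 .
\]
The second inequality follows by expanding the squares. Since $\sum_y\#(B\cap(B'+y))\lessapprox V^2$, some $Z=B\cap(B'+y)$ has $\#Z\gtrapprox V$. Ruzsa's inequality gives $\#Z\cdot\#(B-B')\le\#(B-B)\cdot\#(B'-B')$, which proves \eqref{e:trans}.

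\smallskip\noindent\emph{Step 3: a piece is stable under few dilations.}
Let $B_0$ be a piece in some $X_t$. Let $\Lambda$ be the set of units $\lambda$ with $\lambda B_0\approx B_0$, for a fixed absolute constant in this relation. We claim that, for large $d$,
\begin{equation}\label{e:Lambda}
\#\Lambda\lesssim q^{1/J}.
\end{equation}
Fix a prime $r\mid m$. If $\#\Lambda>r$, there are distinct $\lambda,\lambda'\in\Lambda$ such that $r$ divides $\xi=\lambda-\lambda'$. The Pl\"unnecke--Ruzsa inequality, applied to $B_0\cup\lambda B_0\cup\lambda'B_0$ and $B_0$, gives $\#(B_0+\xi B_0)\lessapprox V$.

By (a) and (b), $B_0$ meets $\gtrapprox V$ classes modulo $\ell$, and $\gtrapprox q^{d/J}$ classes modulo each prime factor of $m$.
\begin{itemize}
\item If $\ell\nmid\xi$, then $\xi B_0\subset rG$ has $\gtrapprox V$ elements. Its translates by elements of $B_0$ that are distinct modulo $r$ are disjoint.
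\item If $\ell\mid\xi$, then some prime factor of $m$ does not divide $\xi$. So $\xi B_0\subset\ell G$ has $\gtrapprox q^{d/J}$ elements. Its translates by elements of $B_0$ that are distinct modulo $\ell$ are disjoint.
\end{itemize}
In both cases $\#(B_0+\xi B_0)\gtrapprox q^{d/J}V$. This is a contradiction for large $d$.

\smallskip\noindent\emph{Step 4: reduction to counting edges.}
By the triangle inequality for $\|\Pi_qg\|_2$, at a cost of $q^\eps$ we may restrict $g$ to a family $\mathcal V$ of pairs $(t,A)$, with $A$ one of the chosen pieces of $X_t$, on which
\[
\#A\sim\alpha,\qquad\|g_t\one_A\|_2\sim w,\qquad\#X_t\sim\nu'.
\]
Here pieces with $\|g_t\one_A\|_2\le q^{-C_2}$ have been discarded, as they contribute $O(1)$. Each time carries $O(\nu'/\alpha)$ elements of $\mathcal V$.

Let $T$ be the set of all times with $\#X_t\sim\nu'$, so that $\#T\lesssim\#X/\nu'$. The modulus $q$ has a bounded number of divisors. So, at the same cost, we may also assume that for each $b\mid q$ the number $\#\{t'\in T:t'\equiv t\ (\mathrm{mod}\ b)\}$ has a fixed dyadic size $M_b^*$ for all times $t$ occurring in $\mathcal V$.

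Let $M_b$ be the largest number of these times in one class modulo $b$. Then $M_b\lesssim M_b^*$. The times occupy $O(\#T/M_b^*)$ classes modulo $b$, and times in one class modulo $q/b$ are distinct modulo $b$. Therefore
\begin{equation}\label{e:profile}
M_bM_{q/b}\lesssim\#T.
\end{equation}

Form a bipartite graph on two copies of $\mathcal V$. Join $(t,A)$ on the left to $(s,B)$ on the right if $t-s$ is a unit and $\|\one_AU_{t-s}\one_B\|\ge q^{-C_2}$. Let $\mathcal E$ be the number of edges. By Step 1 and \eqref{e:AB},
\[
q\|\Pi_qg\|_2^2\lesssim1+\mathcal E\alpha w^2/V,\qquad w^2\#\mathcal V\lesssim1.
\]
So it suffices to prove that
\begin{equation}\label{e:edges}
\mathcal E\lesssim q^{2/J}\frac{\nu'}\alpha\,\Theta\,\#\mathcal V,\qquad
\Theta=\min\big\{(\#T)^{\frac12},\ m\ell^{\frac7{15}}\big\}.
\end{equation}

\smallskip\noindent\emph{Step 5: edges are incidences.}
Assume $\mathcal E>0$, and pass to a nonempty subgraph of minimum degree $\gtrsim\mathcal E/\#\mathcal V$. Let $\mathcal N_i$ be its ball of radius $i$ about a fixed right vertex, whose piece we call $B_0$. For some $i\le(C_2+1)J$ we have $\#\mathcal N_{i+1}\le q^{1/J}\#\mathcal N_i$. Then the number of edges inside $\mathcal N=\mathcal N_{i+1}$ is
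\begin{equation}\label{e:ball}
\gtrsim q^{-1/J}\,\#\mathcal N\cdot\mathcal E/\#\mathcal V .
\end{equation}

By \eqref{e:trans}, two neighbours $(s,B)$ and $(s',B')$ of a left vertex $(t,A)$ satisfy
\begin{equation}\label{e:two}
(t-s)^{-1}B\approx(t-s')^{-1}B'.
\end{equation}
The radius of $\mathcal N$ is absolutely bounded. So each right vertex $(s,B)\in\mathcal N$ has a unit $\gamma$ with $B\approx\gamma B_0$. For each left vertex $(t,A)\in\mathcal N$, choose one neighbour $(s',B')\in\mathcal N$, with unit $\gamma'$, and put $\beta=(t-s')/\gamma'$. By \eqref{e:two}, every edge in $\mathcal N$ then satisfies $(t-s)/(\beta\gamma)\in\Lambda$, with $\Lambda$ as in Step 3.

Split each side of $\mathcal N$ into $O(\nu'/\alpha)$ families, each having at most one vertex at any time. Fix a left family with set of times $T_1$, a right family with set of times $T_2$, and $\lambda\in\Lambda$. We claim that
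\begin{equation}\label{e:inc}
\#\{(t,s)\in T_1\times T_2:\ t-s=\lambda\beta_t\gamma_s\}\lesssim\Theta\,(\#T_1+\#T_2).
\end{equation}
Summing this over the families and over $\lambda$, and comparing with \eqref{e:Lambda} and \eqref{e:ball}, gives \eqref{e:edges}.

For the first bound in \eqref{e:inc}, suppose that $s$ solves the equation with both $t$ and $t'$. Then $(t-s)\beta_{t'}=(t'-s)\beta_t$. Modulo a prime factor of $q$ not dividing $t-t'$, this has at most one solution $s$. So if $b=(t-t',q)$, there are at most $M_{q/b}$ such $s$. For given $t$ and $b$ there are at most $M_b$ choices of $t'$. By \eqref{e:profile}, the number of triples $(t,t',s)$ is $O(\#T_1\#T)$. Cauchy--Schwarz bounds the left side of \eqref{e:inc} by $O((\#T\,\#T_1\,\#T_2)^{1/2})$.

For the second bound, restrict $t$ and $s$ to fixed classes modulo $m$. Then the points $(s/\gamma_s,1/\gamma_s)\in\F_\ell^2$ are distinct, and so are the lines $\{(x,y):ty-x=\lambda\beta_t\}$. There are at most $\ell$ of each, and every solution is an incidence. By the theorem of Stevens--de Zeeuw, the number of incidences is $O(\ell^{7/15})$ times the total number of points and lines. Summing over the $m^2$ pairs of classes gives $O(m\ell^{7/15}(\#T_1+\#T_2))$.
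\end{proof}

\subsection{From the torus to finite groups}
Let $u=U(t)f$, with $f$ as in \eqref{e:Str} and $\|f\|_2=1$. For $Z\subset\T^{1+d}$, let $\rho_q(Z)$ be the \emph{average}, over the cosets of $(q^{-1}\Z/\Z)^{1+d}$, of the norm of $\one_Z\Pi_q\one_Z$ on the coset. The next lemma allows us to work with this average rather than with the supremum. It builds on the method of \cite{Wei}.

\begin{lemma}\label{l:transfer}
Let $E\subset\T^{1+d}$ be measurable and $\delta=\int_E|u|^2$. Let $\mathcal Q$ be a finite set of $\gtrsim PN^{-\eps}$ positive integers. For $q\in\mathcal Q$ let $Z_q\subset E$ satisfy $\|\one_{Z_q}\Pi_q\one_{Z_q}\|\lesssim1/P$. Let either $Z'_q=Z_q$ for all $q$, or $Z'_q=E\setminus Z_q$ for all $q$. Then
\[
\E_{q\in\mathcal Q}\int_{Z'_q}|u|^2\lesssim N^{O(\eps)}\delta^{\frac12}\Big(P^{-1}+\max_q\rho_q(Z'_q)^{\frac12}\Big).
\]
\end{lemma}

\begin{proof}
By Theorem \ref{t:BD} and H\"older's inequality, solutions $v$ with frequencies in $[-2N,2N]^d$ satisfy $\|v\|_2\lesssim N^\eps\|v\|_1$ on $\T^{1+d}$. By the Hahn--Banach theorem, the functional $v\mapsto\langle v,u\rangle$ on such solutions is represented by a function bounded by $O(N^\eps)$. We convolve this function with de la Vall\'ee Poussin kernels. This produces $F$ with $\|F\|_\infty\lesssim N^\eps$ and $\Pi F=u$, whose frequencies satisfy $|\tau-|k|^2|\lesssim N^2$; compare \cite[Lemma 3.2]{Wei}. The divisor bound and Plancherel's theorem give
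\[
\E_q\|\Pi_qF-u\|_2^2\lesssim N^{O(\eps)}P^{-1},\qquad\|\E_q\Pi_qF-u\|_2\lesssim N^{O(\eps)}P^{-1}.
\]
Now write
\[
\int_{Z'_q}|u|^2=\langle F,\Pi_q(u\one_{Z'_q})\rangle-\langle\Pi_qF-u,u\one_{Z'_q}\rangle.
\]
Cauchy--Schwarz, first on each coset and then over the cosets, gives $\|\Pi_q(u\one_{Z'_q})\|_1\le(\rho_q(Z'_q)\delta)^{1/2}$. This bounds the first term.

Since $\Pi_qF-u$ lies in the range of $\Pi_q$,
\[
\E_q|\langle\Pi_qF-u,u\one_{Z_q}\rangle|\lesssim(\delta/P)^{\frac12}\,\E_q\|\Pi_qF-u\|_2\lesssim N^{O(\eps)}\delta^{\frac12}P^{-1}.
\]
This bounds the second term when $Z'_q=Z_q$. For the complement, we also use that $\langle\E_q\Pi_qF-u,u\one_E\rangle$ obeys the same bound.
\end{proof}

\subsection{Proof of Proposition \ref{p:large}}
Put $Q=N^2/H_0$, so that
\[
\mu=Q^{-\frac d2}H_0^{-\frac12}.
\]
For an $n$-set $E$ we must show that $\delta=\int_E|u|^2\lesssim N^\eps/Q$. If $H_0\ge Q^2$, this is \eqref{e:BD}. So we may write
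\[
H_0=Q^{1+\eta},\qquad N=Q^{1+\eta/2},\qquad-0.004\le\eta\le1.
\]
Let $R=Q^{1/J}$. Each choice below depends on finitely many membership conditions and can be made measurably.

\smallskip\noindent\emph{Step 1: choosing small primes.}
Let $\mathcal Q$ consist of the products of $J/2$ distinct primes in $[R,2R]$. For $q\in\mathcal Q$, let $Z_q$ be the set of $(t,x)\in E$ with $\#(E_t\cap(x+G_q))\le Q^2$. By \eqref{e:Ua}, for large $d$,
\[
\|\one_{Z_q}\Pi_q\one_{Z_q}\|\le q^{-1}+Q^2R^{-\frac d2}\lesssim Q^{-\frac12}.
\]
On average a coset of $G_q$ contains at most $\mu q^d\lesssim1$ points of $E_t$. By Markov's inequality, $E\setminus Z_q$ meets a proportion $O(q/Q^2)$ of the space-time cosets. So $\rho_q(E\setminus Z_q)\lesssim1/Q$.

Lemma \ref{l:transfer}, with $P=Q^{1/2}$, shows that the mean of $\int_{E\setminus Z_q}|u|^2$ is $O(N^\eps(\delta/Q)^{1/2})$. We may assume that this is $o(\delta)$, since otherwise we are done. Choose distinct primes $r_1,\dots,r_{2J}\in[R,2R]$ at random, and write $r_S=\prod_{i\in S}r_i$. For some choice, deleting the sets $E\setminus Z_{r_S}$ with $\#S=J/2$ removes at most half of $\delta$. We fix these primes, and again call the remaining set $E$ and its mass $\delta$. Now
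\begin{equation}\label{e:sparse}
\#\big(E_t\cap(x+G_{r_S})\big)\le Q^2\qquad\text{for all }t,\ x\text{ and }\#S\le J/2.
\end{equation}

\smallskip\noindent\emph{Step 2: a large prime.}
Put $j=J/100$ if $\eta\le10^{-4}$, and $j=J/2$ otherwise. Let $P=QR^{-j}$, so that $Q^{1/2}\le P\le Q^{0.99}$. For a prime $\ell\in[P,2P]$, let $Z_\ell$ be the set of $(t,x)\in E$ such that $E_t$ has density at most $Q\mu$ in $x+G_\ell$.

By \eqref{e:Ua}, a nonempty subset $X$ of a space-time coset satisfies
\[
\|\one_X\Pi_\ell\one_X\|\le\ell^{-1}+\ell^{-1-\frac d2}\#X.
\]
The set $E\setminus Z_\ell$ meets a proportion at most $\ell/Q$ of these cosets, and $\mu\ell^{d/2}\lesssim Q^{-d/200}$. Hence, for large $d$,
\[
\|\one_{Z_\ell}\Pi_\ell\one_{Z_\ell}\|\lesssim1/P,\qquad\rho_\ell(E\setminus Z_\ell)\lesssim1/Q.
\]
Lemma \ref{l:transfer} gives
\begin{equation}\label{e:heavy}
\E_\ell\int_{E\setminus Z_\ell}|u|^2\lesssim N^\eps(\delta/Q)^{\frac12}.
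\end{equation}

\smallskip\noindent\emph{Step 3: lowering the density of the slices.}
Let $k\ge j$ be the least integer with $PR^k\ge N$. Then $k-j=\lceil J\max\{\eta,0\}/2\rceil$, and $k\le2J$. Put $Y=Q^{1-j/k}$. We claim that $Z_\ell$ is a disjoint union of sets $Z_\ell^S$, indexed by $S\subset\{1,\dots,k\}$ with $\#S=j$, such that
\begin{equation}\label{e:dens}
\text{each slice of $Z_\ell^S$ has density at most $2^d\mu Y$ in each coset of $G_{\ell r_S}$.}
\end{equation}

Fix a time and a coset of $G_\ell\oplus G_{r_1}\oplus\dots\oplus G_{r_k}$. Whenever the unassigned points have positive density at most $2^d\mu Y$ in a coset of some $G_{\ell r_S}$, assign all unassigned points of that coset to $Z_\ell^S$. Each coset is used at most once, so \eqref{e:dens} holds.

Suppose that the process stops with a remainder of density $\Delta>0$. Since $E$ lies in an $n$-set and $\ell r_1\cdots r_k\ge N$, we have $\Delta\le2^d\mu$. By the definition of $Z_\ell$, the projection of the remainder to $\bigoplus_iG_{r_i}$ has density at least $\Delta/(Q\mu)$. By the stopping rule, its projection to $\bigoplus_{i\notin S}G_{r_i}$ has density less than $\Delta/(2^d\mu Y)$ for every $S$. Each index lies outside a proportion $1-j/k$ of the sets $S$. So the Loomis--Whitney inequality \cite{LW} gives
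\[
\Big(\frac\Delta{Q\mu}\Big)^{1-j/k}<\frac\Delta{2^d\mu Y},
\]
that is, $(\Delta/\mu)^{j/k}>2^d$. This contradiction proves the claim.

\smallskip\noindent\emph{Step 4: conclusion.}
Fix $S$. Let $m=r_S$ and $q=\ell m$, so that $Q\le q\lesssim Q$. Let $X$ be the intersection of $Z_\ell^S$ with a space-time coset modulo $q$. Under our identification, cosets of $G_m$ are classes modulo $\ell$, and cosets of $G_\ell$ are classes modulo $m$. So hypothesis (a) of Proposition \ref{p:finite} is \eqref{e:sparse}, and hypothesis (b) follows from $Q\mu\ell^d\lesssim qVm^{-d}$.

By \eqref{e:dens} we may take $\nu\sim YVH_0^{-1/2}$. The average of $\#X$ over the cosets is at most $\mu q^{d+1}\sim QVH_0^{-1/2}$. Proposition \ref{p:finite} therefore gives
\[
Q\rho_q(Z_\ell^S)\lesssim Q^\eps+Q^{3/J}H_0^{-\frac12}\min\big\{(YQ)^{\frac12},\ YmQ^{\frac7{15}}\big\}.
\]
We check that the last term is bounded.
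\begin{itemize}
\item If $\eta\le10^{-4}$, then $Y\le Q^{0.006}$ and $m\sim Q^{0.01}$. The second entry of the minimum gives a power of $Q$ with exponent at most
\[
3/J-0.498+0.006+0.01+7/15<0.
\]
\item If $\eta>10^{-4}$, then $1-j/k\le\frac\eta{1+\eta}+\frac2J$. The first entry gives an exponent at most
\[
\frac4J-\frac{\eta^2}{2(1+\eta)}<0.
\]
\end{itemize}
Thus $\rho_q(Z_\ell^S)\lesssim N^\eps/Q$.

Since $\Pi_q\le\Pi_\ell$, Step 2 allows us to apply Lemma \ref{l:transfer} to the moduli $\ell r_S$ and the sets $Z_\ell^S$. We obtain $\E_\ell\int_{Z^S_\ell}|u|^2\lesssim N^\eps(\delta/Q)^{1/2}$. Summing over $S$ and adding \eqref{e:heavy} gives $\delta\lesssim N^\eps(\delta/Q)^{1/2}$. This proves Proposition \ref{p:large}.

\section{Proofs of the positive results}\label{s:proof}

\begin{proof}[Proof of Theorem \ref{t:conc}]
Combine Propositions \ref{p:small} and \ref{p:large}. In the latter $n\ge N$, so $N^\eps\le n^\eps$.
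\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Condition \eqref{e:range} says that $1-\frac2p>\frac2{d-1}$. By Theorem \ref{t:conc}, the sum in Lemma \ref{l:red} is then bounded uniformly in $N$. The converse follows from constant data and from Theorem \ref{t:neg}, which is proved below.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:all}]
For (1), put $H=n^{2/(d-2)}$. If $H\le N/10$, Lemma \ref{l:low} and \eqref{e:tail} give $D(n)\lesssim H^{1+\eps}$. If $H>N/10$, then $N^2\mu^{2/(d+2)}\lesssim H$, and \eqref{e:BD} gives the same bound. Now apply Lemma \ref{l:red}.

For (2), use Proposition \ref{p:small} when $H_0\le N^{1/20}$. For larger $n$, the hypothesis and H\"older's inequality give $D(n)\lesssim N^\eps n^{1-2/p_0}$, and $N^\eps$ is at most a small power of $n$. Again Lemma \ref{l:red} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:end}]
Use Theorem \ref{t:conc} for $n\le N^{2(d-1)/3}$ and \eqref{e:BD} for larger $n$. In both ranges $n^{-2/d}D(n)\lesssim N^{4/(3d)+\eps}$. Lemma \ref{l:red} finishes the proof.
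\end{proof}

\section{Proof of Theorem \ref{t:neg}}\label{s:neg}

We first build an example modulo a prime. It focuses at a point for half of all times, and concentrates on the null cone for the other half.

\begin{lemma}\label{l:local}
Let $d\ge4$ be even and let $\ell\equiv1\pmod4$ be prime. There is a nonzero function $v$ on $\F_\ell^d$ such that, with counting measure,
\[
\sum_{t\in\F_\ell}\|U_tv\|_p^2\ge\big(1+\tfrac1{10}\ell^{\kappa-1}\big)\|v\|_2^2.
\]
\end{lemma}

\begin{proof}
The quadratic Gauss sums modulo $\ell$ equal $\pm\sqrt\ell$, and $d$ is even. So, if $\delta_0$ is the indicator of the origin,
\[
U_a\delta_0(x)=\ell^{-\frac d2}e(-\overline{4a}\,|x|^2/\ell)\qquad(a\ne0).
\]
For the same reason the cone $\{|x|^2=0\}$ has $\ell^{d-1}+(\ell-1)\ell^{d/2-1}\ge\ell^{d-1}$ points.

Take $\Sigma\subset\F_\ell$ with $\#\Sigma=(\ell-1)/2$, and put
\[
v=\sum_{s\in\Sigma}U_{-s}\delta_0,\qquad\sigma=1+(\#\Sigma-1)\ell^{-\frac d2}\in[1,2].
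\]
For $t\in\Sigma$ we have $U_tv(0)=\sigma$. Hence $\|v\|_2^2=\sum_{t\in\Sigma}U_tv(0)=\sigma\#\Sigma$, and
\begin{equation}\label{e:onS}
\sum_{t\in\Sigma}\|U_tv\|_p^2\ge\sigma^2\#\Sigma=\sigma\|v\|_2^2.
\end{equation}
For $t\notin\Sigma$ we have $U_tv=\ell^{-d/2}\#\Sigma$ on the cone. Therefore
\[
\sum_{t\notin\Sigma}\|U_tv\|_p^2\ge\frac{(\ell-\#\Sigma)\#\Sigma}\sigma\,\ell^{-d+\frac{2(d-1)}p}\|v\|_2^2\ge\tfrac1{10}\ell^{\kappa-1}\|v\|_2^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:neg}]
Let $M$ be the product of the primes $\ell\equiv1\pmod4$ with $\ell\le\frac14\log N$. Then $M\le N^{1/2}$. We have $G_M=\bigoplus_\ell G_\ell$, and the times $a/M$ decompose in the same way. Moreover $U(a_\ell/\ell)$ acts only on the factor $G_\ell$. So the tensor product $v$ of the functions from Lemma \ref{l:local} satisfies
\[
\sum_{a\bmod M}\|U_av\|_p^2\ge\|v\|_2^2\prod_{\ell\mid M}\big(1+\tfrac1{10}\ell^{\kappa-1}\big).
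\]

Let $\psi\ge0$ be a nonzero smooth function supported in $[-1,1]^d$. Put
\[
\varphi(x)=\sum_k\psi(k/N)e(k\cdot x),\qquad f(x)=\sum_{y\in G_M}v(y)\varphi(x-y).
\]
Then $\operatorname{supp}\hat f\subset[-N,N]^d$, and
\[
U(a/M+\beta)f(x)=\sum_{y\in G_M}U_av(y)\,U(\beta)\varphi(x-y).
\]
Let $|\beta|\le cN^{-2}$ with $c$ small. Then $|U(\beta)\varphi(x)|\gtrsim N^d$ for $\|x\|\le c/N$. By Poisson summation, $|U(\beta)\varphi(x)|\lesssim_AN^d(1+N\|x\|)^{-A}$ for every $A$. The points of $G_M$ are $N^{-1/2}$-separated, so the overlap between the summands is negligible. Thus
\[
\|U(a/M+\beta)f\|_p\gtrsim N^{d-\frac dp}\|U_av\|_p,\qquad\|f\|_2\lesssim N^{\frac d2}\|v\|_2.
\]
Squaring, integrating in $\beta$ and summing in $a$, we obtain
\[
S_p(N)^2\gtrsim\prod_{\ell\mid M}\big(1+\tfrac1{10}\ell^{\kappa-1}\big).
\]
By the prime number theorem in arithmetic progressions, $\sum_{\ell\mid M}\ell^{\kappa-1}$ is $\gtrsim(\log N)^\kappa/\log\log N$ if $\kappa>0$, and $\gtrsim\log\log\log N$ if $\kappa=0$. The theorem follows.
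\end{proof}

\section{Appendix}

\subsection{A remark on the trilinear estimate for the Zakharov system}
For $d\ge7$, Theorem \ref{t:all} applies with $p=4$. If $f_1$ and $f_2$ have frequencies in $[-N,N]^d$, H\"older's inequality then gives
\[
\int_{\T\times\T^d}|U(t)f_1|\,|U(t)f_2|\,|w|\,dx\,dt\lesssim N^{\frac d2-2}\|f_1\|_2\|f_2\|_2\|w\|_{L^\infty_tL^2_x}.
\]
So in these dimensions the trilinear estimate of \cite{KNS} holds without $N^\eps$, and $w$ need not solve any equation.

\subsection{A remark on dimension four and on odd dimensions}
For $d=4$, take $\Sigma=\F_\ell$ in the proof of Lemma \ref{l:local}. Then \eqref{e:onS} gives the factor $1+(\ell-1)\ell^{-2}$, whose product over $\ell$ diverges. So on $\T^4$ the scale-invariant estimate fails for every $p\le\infty$.

For odd $d$, the kernel $U_a\delta_0$ contains the Legendre symbol of $a$, and the contributions on the null cone cancel. It is therefore possible that the true range in odd dimensions is larger than \eqref{e:range}.

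\begin{thebibliography}{99}

\bibitem{B93} J. Bourgain, \emph{Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations. I}, Geom. Funct. Anal. 3 (1993), 107--156.

\bibitem{BD} J. Bourgain and C. Demeter, \emph{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. 182 (2015), 351--389.

\bibitem{BGT} N. Burq, P. G\'erard and N. Tzvetkov, \emph{Strichartz inequalities and the nonlinear Schr\"odinger equation on compact manifolds}, Amer. J. Math. 126 (2004), 569--605.

\bibitem{DJLM} S. Dasu, H. Jung, Z. K. Li and J. Madrid, \emph{Mixed norm $l^2$ decoupling for paraboloids}, arXiv:2303.04773.

\bibitem{KT} M. Keel and T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998), 955--980.

\bibitem{KV} R. Killip and M. Vi\c{s}an, \emph{Scale invariant Strichartz estimates on tori and applications}, Math. Res. Lett. 23 (2016), 445--472.

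\bibitem{KNS} S. Kinoshita, S. Nakamura and A. Sanwal, \emph{Decoupling inequality for paraboloid under shell type restriction and its application to the periodic Zakharov system}, arXiv:2212.01805.

\bibitem{Lewko} M. Lewko, \emph{New restriction estimates for the 3-d paraboloid over finite fields}, Adv. Math. 270 (2015), 457--479.

\bibitem{LW} L. H. Loomis and H. Whitney, \emph{An inequality related to the isoperimetric inequality}, Bull. Amer. Math. Soc. 55 (1949), 961--962.

\bibitem{MT} G. Mockenhaupt and T. Tao, \emph{Restriction and Kakeya phenomena for finite fields}, Duke Math. J. 121 (2004), 35--74.

\bibitem{Pezzi} D. Pezzi, \emph{Sharp eigenfunction bounds on the torus for large $p$}, arXiv:2603.10927.

\bibitem{SdZ} S. Stevens and F. de Zeeuw, \emph{An improved point-line incidence bound over arbitrary fields}, Bull. Lond. Math. Soc. 49 (2017), 842--858.

\bibitem{TV} T. Tao and V. Vu, \emph{Additive Combinatorics}, Cambridge University Press, 2006.

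\bibitem{Wei} L. Wei, \emph{Sharp endpoint Strichartz estimates on the torus from a single subcritical estimate}, arXiv:2612.43362.

\end{thebibliography}

\end{document}
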